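\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lessapprox}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Trapped sound and polynomial lifespan for 3d compressible Euler flows with rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that both global and almost global existence fail for small, localized solutions of the compressible Euler equations with Coriolis force. Among data of size $\delta$ with $m$ derivatives and $m$ spatial weights, the shortest lifespan lies between $\delta^{-cm}$ and $\delta^{-16m}$. The singularities are caused by a column which rotation builds along its axis, and which acts as a waveguide for sound.
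\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The lifespan of small localized solutions}
The density $n$ and the velocity $u$ of an isentropic gas in a uniformly rotating frame satisfy
\begin{equation}\label{E1}
\partial_tn+\dv(nu)=0,\qquad \partial_tu+u\cdot\nabla u+e_3\times u+n^{-1}\nabla p(n)=0,\qquad p(n)=n^\gamma/\gamma,
\end{equation}
on $\R^3$, where $\gamma>1$. We study the rest state $(n,u)=(1,0)$. With $\alpha=(\gamma-1)/2$ and $n^\alpha=1+\alpha\rho$, the unknown $W=(\rho,u)$ solves the symmetric hyperbolic system
\begin{equation}\label{E2}
\begin{aligned}
\partial_t\rho+u\cdot\nabla\rho+(1+\alpha\rho)\dv u&=0,\\
\partial_tu+u\cdot\nabla u+e_3\times u+(1+\alpha\rho)\nabla\rho&=0.
\end{aligned}
\end{equation}
Let $T_*(W_0)$ be the maximal forward time of existence for data $W_0\in H^3$. Higher regularity persists up to $T_*$, and if $T_*<\infty$ then $\int_0^{T_*}\|\nabla W\|_{L^\infty}dt=\infty$.

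Ko, Pausader, Takada and Widmayer \cite{KPTW} proved that $T_*\gtrsim\delta^{-2+}$ for data of size $\delta$ in $H^m$, $m>7/2$, and asked whether small data lead to global solutions. The two model problems contained in \eqref{E2} behave very well for localized data. Irrotational flows without Coriolis force exist \emph{almost globally}, that is, for a time $\exp(c/\delta)$ \cite{JK,Sid91}, and incompressible rotating flows exist globally \cite{GPW,RT}. In both cases smallness in one fixed weighted Sobolev norm suffices. Our main result shows that the full system behaves like neither model.

\begin{theorem}\label{T1}
There is $c_\gamma>0$ such that for every integer $m\ge4$ and all $0<\delta\le\delta_0(m,\gamma)$,
\[
\delta^{-c_\gamma m}\ \le\ \inf\big\{T_*(W_0):\ \|\ip{x}^mW_0\|_{H^m}\le\delta\big\}\ \le\ \delta^{-16m}.
\]
\end{theorem}

The upper bound comes from an instability. For $G=(\rho,u)$ put $\mathfrak m(G)=\int(\rho+u_3)\,dx$.

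\begin{theorem}\label{T2}
Let $G\in C_c^\infty(\R^3;\R^4)$ satisfy $\mathfrak m(G)<0$, and let $m\ge3$, $k\ge1$ be integers. For every sufficiently small $\delta>0$ there is $W_0^*\in C_c^\infty$ with
\[
\|\ip{x}^k(W_0^*-\delta G)\|_{H^m}\le\delta^2,
\]
such that $T_*(W_0)\le\delta^{-2m-12k-8}$ for all $W_0$ in an $H^3$ neighborhood of $W^*_0$.
\end{theorem}

By Theorem \ref{T1}, $T_*(\delta G)$ grows faster than any power of $1/\delta$ when $G$ is a fixed Schwartz function. For a generic $G$, nothing more is true.

\begin{corollary}\label{C3}
Let $\mathcal T:(0,1)\to(0,\infty)$ satisfy $\delta^M\mathcal T(\delta)\to\infty$ as $\delta\to0$, for every $M$. Then for all $G$ in a residual subset of $\mathcal S(\R^3;\R^4)$ there are nonzero reals $\delta_j\to0$ with $T_*(\delta_jG)\le\mathcal T(|\delta_j|)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item No symmetry and no condition on the vorticity is assumed.
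\item If $W$ solves \eqref{E2}, then $cW(t/\varepsilon,x/(c\varepsilon))$ solves the system with sound speed $c$ and rotation speed $\varepsilon^{-1}$. Thus almost global existence fails for all finite, nonzero values of these parameters. When $c\varepsilon=1$ and $\varepsilon\to0$, data of unit size correspond to $\delta=\varepsilon$.
\item For Gevrey profiles the lower bound becomes a stretched exponential, see Remark \ref{Gev}.
\item We do not determine the best multiple of $m$ in Theorem \ref{T1}, and we do not describe the singularity. The support of $W_0^*$ grows as $\delta\to0$; data supported in a fixed ball may live longer.
\end{enumerate}
\end{remark}

\subsection{Main strategy}
Behind the acoustic front, the linear solution with data $\delta G$ has a wake along the axis, the upper end of a Taylor column. If $\mathfrak m(G)<0$, then at a distance $L\gg1$ behind the front, sound travels upwards with speed close to
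\[
1-\frac\beta tJ_0\Big(|x_h|\sqrt{2L/t}\Big)\approx1-\frac\beta t+\frac{\beta L|x_h|^2}{2t^2},\qquad\beta\sim\delta .
\]
Nearly vertical rays therefore obey $\ddot x_h=-\beta Lt^{-2}x_h$. However small $\delta$ is, this lens has strength of order one at depth $L\sim1/\delta$. For $\beta L=1/4$ there is a beam of rays $x_h\propto\sqrt t$. A sound pulse carried by this beam decays like $t^{-1/2}$ instead of $t^{-1}$, so a pulse of size $\kappa$ should break before time $\kappa^{-2}$. To follow the rays, the pulse needs a frequency only slightly above $1/\delta$. Hence $\kappa=\delta^{Cm}$ is compatible with smallness in the norm of Theorem \ref{T1}. We prove breakdown by testing the conservation laws against an exponential weight which travels along the beam.

This requires the nonlinear flow carrying the wake to stay within $\delta^{2-}$ of the linear one in $L^1_tL^\infty_x$, for an arbitrarily long polynomial time. The same estimate gives the lower bound in Theorem \ref{T1}. We obtain it from pointwise bounds on space-time Fourier transforms. They close up to logarithms because a wave is determined by its group velocity (Lemma \ref{sep}). Angular regularity converts them into decay.

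\subsubsection{Comparison to previous works}
The lifespan bounds of \cite{NS,Mu,KPTW} rest on Strichartz estimates and do not use localization. A lower bound with an exponent proportional to the regularity was proved for axisymmetric incompressible flows in \cite{GHPW}, and was later superseded by global existence. Here such a bound is the true behavior. We use the anisotropic localizations of \cite{GHPW,GPW,KPTW}. Our norms are related to the Fourier--Lebesgue restriction norms of \cite{Gr}, and gains from angular regularity are familiar from \cite{Ste,DIP}.

Without rotation, breakdown of small solutions goes back to Sideris \cite{Sid85}; see \cite{CM,KWYY} for the formation of shocks. From \cite{Sid85} we take the idea of combining convexity of the flux with finite speed of propagation. Exponential test functions were used for wave equations with a potential in \cite{YZ}, and for the Euler equations in \cite{JZ}. In \cite{Sid85,JZ,Sid26} the comparison is with a constant state, and the resulting times are exponentially long. We compare with a nonconstant dispersing flow.

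\subsection{Structure of the paper}
Section \ref{S2} collects energy estimates and Section \ref{S3} treats the linear flow. Sections \ref{S4} and \ref{S5} prove long time existence. The singular solutions are constructed in Section \ref{S6}.

\subsection{Notation}
Constants may depend on $\gamma$. We write $x=(x_h,x_3)$, $r=|\xi_h|$, $z=\xi_3$. The spatial Fourier transform is $\hat f$, and $\tilde f(\tau,\xi)=\int e^{it\tau}\hat f(t,\xi)dt$. Fix an even $\chi\in C_c^\infty([-2,2])$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$. Put $\chi_R=\chi(|x_h|/R)$ and $\chi_0=0$.

A function has \emph{degree} at most $N$ if its Cartesian components are trigonometric polynomials of degree at most $N$ in the azimuthal angle. The Fourier transform preserves the degree, and degrees add under products. The function is \emph{$N$-limited} if moreover $\hat f$ is supported in $\{|\xi|\le N\}$. In Sections \ref{S3} and \ref{S4}, $N,T\ge4$ are powers of two and time norms are taken on $[0,T]$ unless indicated. We write
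\[
X\les Y\quad\text{if}\quad X\le C(N\log T)^CY.
\]

\section{Energy estimates}\label{S2}
Write \eqref{E2} as $\partial_tW+\LL W+\sum_jA_j(W)\partial_jW=0$. Here $\LL(\rho,u)=(\dv u,\nabla\rho+e_3\times u)$ is skew-adjoint, and the matrices $A_j(W)$ are symmetric and linear in $W$. We use the local theory of \cite{Kato} freely.

\begin{lemma}\label{stab}
Let $s\ge3$ be an integer and $J$ a compact interval with endpoint $t_1$. Let $W^a\in C(J;H^{s+1})$ solve \eqref{E2} with error $\mathcal R$, and assume $\|W^a\|_{L^1(J)W^{s+1,\infty}}\le1$. If
\[
E:=\|W(t_1)-W^a(t_1)\|_{H^s}+\|\mathcal R\|_{L^1(J)H^s}\le c_s/|J|,
\]
then the solution $W$ exists on $J$ and $\|W-W^a\|_{L^\infty(J)H^s}\lesssim_sE$.
\end{lemma}
\begin{proof}
The difference $V=W-W^a$ solves $\partial_tV+\LL V+\sum A_j(W^a+V)\partial_jV=-\sum A_j(V)\partial_jW^a-\mathcal R$. The usual commutator estimate gives
\[
\Big|\frac d{dt}\|V\|_{H^s}\Big|\lesssim_s\big(\|W^a\|_{W^{s+1,\infty}}+\|V\|_{H^s}\big)\|V\|_{H^s}+\|\mathcal R\|_{H^s}.
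\]
Gr\"onwall's inequality closes the bootstrap $\|V\|_{H^s}\le1/|J|$.
\end{proof}

Now let $W,\bar W\in C([t_0,T];H^3)$ be two solutions with positive densities, which agree outside a compact set at time $t_0$. Both properties are preserved by the flow. Put
\begin{gather*}
V^0=n-\bar n,\qquad V'=nu-\bar n\bar u,\qquad v=u-\bar u,\qquad \mathfrak p=p(n)-p(\bar n)-p'(\bar n)V^0\ge0,\\
\mathcal Q=nv\otimes v+\mathfrak p\,\mathrm{Id},\qquad \eta=\tfrac12n|v|^2+\tfrac1{\gamma-1}\mathfrak p.
\end{gather*}
Then $V'=nv+V^0\bar u$, and \eqref{E1} gives
\begin{equation}\label{diff}
\begin{gathered}
\partial_tV^0+\dv V'=0,\\
\partial_tV'+e_3\times V'+\nabla(p'(\bar n)V^0)+\dv\big(\bar u\otimes V'+V'\otimes\bar u-V^0\bar u\otimes\bar u+\mathcal Q\big)=0.
\end{gathered}
\end{equation}

\begin{lemma}\label{rel}
\begin{enumerate}
\item We have $\int\eta(t)dx\le\exp\big(C\int_{t_0}^t\|\nabla\bar u\|_{L^\infty}\big)\int\eta(t_0)dx$.
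\item Let $\psi\in C^1$ satisfy $\nabla\psi\ne0$ and $\partial_t\psi+\bar u\cdot\nabla\psi+(1+\alpha\bar\rho)|\nabla\psi|\le0$ on $\{\psi=0\}$. If $W=\bar W$ in $\{\psi>0\}$ at time $t_0$, the same holds on $[t_0,T]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The relative energy identity $\frac d{dt}\int\eta=-\int\nabla\bar u:\mathcal Q$ of \cite{Daf} is unchanged by rotation, since $nv\cdot(e_3\times v)=0$. This gives (1). For (2), the difference $V=W-\bar W$ solves $\partial_tV+\LL V+\sum A_j(\bar W)\partial_jV=-\sum A_j(V)\partial_jW$. The largest eigenvalue of the spatial principal symbol at $\nabla\psi$ is $\bar u\cdot\nabla\psi+(1+\alpha\bar\rho)|\nabla\psi|$. So the boundary term in $\frac d{dt}\int_{\psi>0}|V|^2$ is nonpositive, and Gr\"onwall's inequality applies.
\end{proof}

\section{Linear analysis}\label{S3}

\subsection{Dispersion relations}
Let $iM(\xi)$ be the symbol of $\LL$, and let $d_1=|\xi-e_3|$, $d_2=|\xi+e_3|$. The Hermitian matrices $M^\pm(k)(\rho,u)=(k\cdot u,\rho k\mp ik\times u)$ satisfy
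\[
M^\pm(k)^2=|k|^2,\qquad[M^+(k),M^-(l)]=0,\qquad2M(\xi)=M^-(\xi-e_3)+M^+(\xi+e_3).
\]
Hence $e^{-itM}=\sum_\La e^{-it\La}\Pi_\La$, where the sum is over the signs $\iota_1,\iota_2=\pm1$ and
\[
\La=\frac{\iota_1d_1+\iota_2d_2}2,\qquad\Pi_\La=\frac14\Big(1+\iota_1\frac{M^-(\xi-e_3)}{d_1}\Big)\Big(1+\iota_2\frac{M^+(\xi+e_3)}{d_2}\Big).
\]
These four branches are the functions $\pm\Sigma,\pm\Omega$ of \cite{KPTW}, with $\Sigma=(d_1+d_2)/2$ and $\Omega=z/\Sigma$. The orthogonal projections $\Pi_\La$ have degree at most $2$.

We also view $\La$ as a function of $(r,z)\in\R^2$, even in $r$. For $r\neq0$ put
\[
\La^*=\tfrac12(\iota_2d_2-\iota_1d_1),\qquad D=\La^2-\La^{*2}=\iota_1\iota_2d_1d_2,\qquad a=r/D,\qquad g=(\La^2-1)/D.
\]
Then $r^2=(\La^2-1)(1-\La^{*2})$, and differentiation gives
\begin{equation}\label{id}
z=\La\La^*,\qquad(\partial_r\La,\partial_z\La)=(a\La,g\La^*),\qquad|\nabla\La|^2=g\in[0,1],\qquad a^2=g(1-g).
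\end{equation}
The bounds $|(r\partial_r)^jf|\lesssim_j|f|$ hold for $f=d_1,d_2,\Sigma$, and are preserved by products and quotients. Since $\partial_r\La=r\La/D$, we get
\begin{equation}\label{symb}
|(r\partial_r)^j\partial_r\La|\lesssim_j|\partial_r\La|,\qquad|(r\partial_r)^j\Pi_\La|\lesssim_j1,\qquad|\partial_r\La|\gtrsim|rz|\ip{\xi}^{-3}.
\end{equation}

The next lemma is uniform near the axis and near the conical points $\pm e_3$.

\begin{lemma}\label{sep}
For $j=1,2$, let $\La_j$ be a branch and $\xi_j=(r_j,z_j)\in\R^2$, with $r_j\ne0$ and $|\xi_j|\le N$. Let $\la\sim\max|r_j|$ and $\iota=\operatorname{sgn}(a_1a_2)$. Then
\[
\frac{|r_1-\iota r_2|}\la+|z_1-\iota z_2|\les\Delta:=\frac{|\partial_r\La_1(\xi_1)-\partial_r\La_2(\xi_2)|}\la+\frac{|\partial_z\La_1(\xi_1)-\partial_z\La_2(\xi_2)|}{\la^2}.
\]
\end{lemma}
\begin{proof}
The substitution $(\xi,\iota_1,\iota_2)\mapsto(-\xi,-\iota_2,-\iota_1)$ preserves $\nabla\La$ and reverses the sign of $a$. So we may assume $\iota=1$, and also $|a_1|\ge|a_2|$. The quantities $\La_j,\La_j^*,D_j$ are $\les1$. Hence $\la\les|a_1|$ and $|\partial_r\La_j|\les|a_1|$.

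From $g=|\nabla\La|^2$ we get $|g_1-g_2|\les|a_1|\la\Delta$. From $a^2=g(1-g)$ we then get $|a_1-a_2|\les\la\Delta$. The formula for $\nabla\La$ now gives
\[
|a_1||\La_1-\La_2|\les\la\Delta,\qquad g_1|\La_1^*-\La_2^*|\les|a_1|\la\Delta.
\]
As $g_1\ge a_1^2$, it follows that $|z_1-z_2|+|D_1-D_2|\les\la\Delta/|a_1|\les\Delta$. Finally, $r=aD$ gives $|r_1-r_2|\les\la\Delta$.
\end{proof}

We combine this with an elementary fact, in the spirit of \cite{BGZZ}. All sets and phases to which it is applied are semialgebraic, with complexity bounded independently of all parameters.

\begin{lemma}\label{vdc}
Let $S\subset\R^2$ have diameter at most $d$, and let $\phi$ be real and smooth near $S$. Assume that both are semialgebraic of bounded complexity and that $|\nabla\phi|\ge b>0$ on $S$. Then for $h>0$ and $\tau,t\in\R$,
\[
|S\cap\{|\phi-\tau|\le h\}|\lesssim hd/b,\qquad\Big|t\int_Se^{it\phi}\Big|\lesssim d/b.
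\]
\end{lemma}
\begin{proof}
After splitting $S$ we may assume $|\partial_1\phi|\ge b/2$. Each line in the first direction meets $S$ in $O(1)$ points and intervals on which $\partial_1\phi$ is monotone and has one sign. On each interval use the mean value theorem, respectively one integration by parts. Then integrate in the second variable.
\end{proof}

\subsection{Strichartz and propagation estimates}
Stationary phase in $J_n(s)=\frac1{2\pi}\int_0^{2\pi}e^{is\sin\theta}e^{-in\theta}d\theta$ uses finitely many derivatives of the amplitude $e^{-in\theta}$. So for $|n|\lesssim N$ and $s\ge0$,
\begin{equation}\label{bes}
J_n(s)=\sum_\pm e^{\pm is}H_{n,\pm}(s),\qquad|H^{(j)}_{n,\pm}(s)|\les\ip{s}^{-1/2-j}\quad(j\le2).
\end{equation}
Expanding in angular modes, we find for $f$ of degree at most $N$ that
\begin{equation}\label{L1}
|((1-\chi_R)f)^\wedge(\xi)|\les\ip{Rr}^{-1/2}\|f\|_{L^1}.
\end{equation}

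\begin{proposition}\label{str}
If $f$ is $4N$-limited, then $\|e^{-t\LL}f\|_{L^2L^\infty}\les\|f\|_{L^2}$. If moreover $r\sim\la$ on the support of $\hat f$, then
\[
\|1_{|x_h|\ge R}\,e^{-t\LL}f\|_{L^2L^\infty}\les\ip{R\la}^{-1/2}\|f\|_{L^2},\qquad R\ge0.
\]
\end{proposition}
\begin{proof}
Let $S=\{\la/2<r\le\la,\ |z|\le4N\}\subset\R^2$, with $\la\lesssim N$. We claim that for $y\in\R^2$ and $|t|\le T$,
\begin{equation}\label{disp}
\Big|\int_Se^{i(y\cdot(r,z)-t\La)}drdz\Big|\les\la^{-1}\ip{t}^{-1}.
\end{equation}
This is trivial for $|t|\le1$. Otherwise use the variables $(r/\la,z)$ and write the phase as $t\la^2\phi$. By Lemma \ref{sep}, with $\iota=1$, the set $\{|\nabla\phi|\le b\}$ has diameter $\les b$. Lemma \ref{vdc} bounds by $\les(|t|\la^2)^{-1}$ the integral over each set $\{b<|\nabla\phi|\le2b\}$, with $b\in[1/T,1/2]$ dyadic, and the integral over $\{|\nabla\phi|>1\}$. The remaining set has area $\les T^{-2}$. With the Jacobian $\la$, this proves \eqref{disp}. By $TT^*$ and Young's inequality in time,
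\begin{equation}\label{2d}
\Big\|\int_Se^{i(y\cdot(r,z)-t\La)}h\,rdrdz\Big\|_{L^2_tL^\infty_y}\les\|h\|_{L^2(S,\,rdrdz)}.
\end{equation}

For $\hat f$ supported in $\la/2<r\le\la$, expand $\Pi_\La\hat f$ in its $O(N)$ angular modes $h_n(r,z)$. At $|x_h|=s$ we must bound $\int_SJ_n(sr)e^{i(x_3z-t\La)}h_n\,rdrdz$. Insert \eqref{bes} and write
\[
H_{n,\pm}(sr)=H_{n,\pm}(s\la/2)+\int_{\la/2}^\la1_{r>r'}\,sH_{n,\pm}'(sr')\,dr'.
\]
For $s\ge R$ the first term is $\les\ip{R\la}^{-1/2}$, and $|sH_{n,\pm}'(sr')|\les\la^{-1}\ip{R\la}^{-1/2}$. Applying \eqref{2d} to $h_n$ and to $1_{r>r'}h_n$ proves the second assertion. For the first, sum over dyadic $\la\ge1/T$ and use Bernstein's inequality where $r\le1/T$.
\end{proof}

For dyadic $\la\in(1/T,N]$ put $\varphi_\la(s)=\chi(s/\la)-\chi(2s/\la)$, and put $\varphi_{1/T}(s)=\chi(Ts)$. A \emph{box} is a pair $Q=(\la,q)$ of dyadic numbers in $[1/T,N]$, and $P_Q$ is the multiplier $\varphi_\la(r)\varphi_q(z)$. There are $\les1$ boxes. The $P_Q$ are uniformly bounded on every $L^p$, and they sum to the identity on $N$-limited functions.

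Let $I_1=[0,2]$, and let $I_K=[K,2K]$ for dyadic $K\in[2,T/2]$. With a small absolute constant $c_0$, set
\[
R_{K,Q}=c_0N^{-3}K\la q.
\]
By \eqref{symb}, this is less than the horizontal distance traveled in time $K$ by waves with $r\sim\la$, $|z|\sim q$. Note that $\la R_{K,Q}\ge1$ forces $\la,q>1/T$.

\begin{lemma}\label{out}
Let $K\ge4$ and $R=R_{K,Q}\ge1/\la$. Let $\mathfrak F$ be a finite measure on $\R^{1+3}$ supported in $\{0\le t\le K/2,\ |x_h|\le2R\}$, with $|\tilde{\mathfrak F}|\le1$. Then $V(t)=P_Q\int e^{-(t-s)\LL}\mathfrak F(s)ds$ satisfies, for $t\in I_K$,
\[
\|V(t)\|_{L^2(|x_h|\le2R)}\les K^{-1/2},\qquad\|V(t)\|_{L^\infty(|x_h|\le2R)}\les K^{-1}.
\]
\end{lemma}
\begin{proof}
Take the Fourier transform in $x_3$, fix $|z|\sim q$ and a branch, and let $\La_0=\La(\la,z)$. The corresponding part of $V$ is the convolution in $(t,x_h)$ of the source with $e^{-it\La_0}\mathcal K$, where
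\[
\mathcal K(t,y)=(2\pi)^{-2}\int e^{i(y\cdot\xi_h-t(\La-\La_0))}\varphi_\la(r)\varphi_q(z)\Pi_\La\,d\xi_h.
\]
By the support assumptions, we may multiply $\mathcal K$ by a cutoff adapted to $\{K/4\le t\le4K,\ |y|\le8R\}$. On this set $|t\partial_r\La|\ge2|y|$. So the $r$-derivative of the phase has size $\mu/\la$, where $\mu=K\la|\partial_r\La(\la,z)|\gtrsim R\la\ge1$.

By \eqref{symb}, each integration by parts in $r$ gains $\mu^{-1}$, while each derivative $K\partial_t$ or $R\nabla_y$ costs at most $\mu$. Integrate by parts four times. The truncated kernel, rescaled to unit size, then has $H^2(\R^3)$ norm $\lesssim\la^2\mu^{-2}\lesssim R^{-2}$. Its Fourier transform obeys the same bound in $L^1$.

By Parseval's identity and $|\tilde{\mathfrak F}|\le1$, the partial Fourier transform of $V$ is $O(R^{-2})$ for $|x_h|\le2R$. Thus the two norms are $\lesssim(qR^{-2})^{1/2}$ and $\lesssim qR^{-2}$. Finally $qR^{-2}\le\la q/R\les K^{-1}$.
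\end{proof}

\subsection{The wake}
The propagator has an explicit kernel. Formulas of this type go back to Maslennikova \cite{Mas}; we derive what we need.

\begin{lemma}\label{wake}
Let $G\in C_c^\infty$ and $B\ge1$.
\begin{enumerate}
\item For large $t$ and $|x|\ge t/2$ we have $|e^{-t\LL}G(x)|\lesssim_Gt^{-1}$.
\item If $L$ is large, $t\ge L^3$, $|t-x_3-L|\le B$ and $|x_h|^2\le Bt/L$, then
\[
e^{-t\LL}G(x)=\frac{\mathfrak m(G)}{4\pi t}J_0\Big(|x_h|\sqrt{2L/t}\Big)(1,e_3)+O_{G,B}\Big(\frac1{Lt}\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[
S=|x_h|^2\Big(\frac{t^2}{|x|^2}-1\Big),\qquad\mathcal J=1_{|x|<t}\,J_0(\sqrt S),\qquad E_0=\frac{\mathcal J}{4\pi|x|},\qquad E_1=\frac{tx_3}{|x|^2}E_0.
\]
For $\tau>0$ we use the classical formula
\[
\int_d^\infty e^{-\tau t}J_0\big(b\sqrt{t^2-d^2}\big)dt=(\tau^2+b^2)^{-1/2}e^{-d\sqrt{\tau^2+b^2}}.
\]
It shows that the Laplace transform of $E_0$ is $Y=e^{-\varrho}/(4\pi\varrho)$, with $\varrho^2=(\tau^2+1)|x_h|^2+\tau^2x_3^2$. That of $E_1$ is $-x_3|x|^{-2}\partial_\tau Y=-\tau^{-1}\partial_3Y$. Since $Y$ is a rescaled Yukawa potential, their Fourier transforms are $\tau/\mathsf P$ and $-i\xi_3/\mathsf P$, where
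\[
\mathsf P=\tau^4+(1+|\xi|^2)\tau^2+\xi_3^2=\det(\tau+iM(\xi)).
\]
The adjugate of $\tau+iM(\xi)$ is a cubic polynomial. It vanishes when $\tau=\xi_3=0$, because $M$ then has rank two. So it equals $\tau Q_0(\tau,i\xi)-i\xi_3Q_1(\tau,i\xi)$, with matrix polynomials $Q_j$ of degree at most two. Hence
\[
e^{-t\LL}G=\sum_{j=0,1}\big(Q_j(\partial_t,\nabla)E_j\big)(t)*G,\qquad t>0.
\]
At $\xi_h=0$ the components $(\rho,u_3)$ decouple from $u_h$. Computing the adjugate there gives $Q_0(0)(\rho,u)=(\rho,u_3e_3)$ and $Q_1(0)(\rho,u)=(u_3,\rho e_3)$.

The bounded function $\mathcal J$ depends only on $t^2-|x|^2$ and $x/|x|$. So $\partial_t\mathcal J=-t|x|^{-2}x\cdot\nabla\mathcal J$ in the sense of distributions for $x\ne0$. In $|x|\ge t/4$ we can therefore write $Q_jE_j=\sum_{|b|\le2}\partial_x^b(c_b\mathcal J)$ with $|c_b\mathcal J|\lesssim1/t$. Moving the derivatives onto $G$ proves (1).

In (2), the points within a bounded distance of $x$ satisfy the same conditions with a larger $B$. At these points $t^2/|x|^2-1=(2L/t)(1+O(1/L))$, so they lie inside the cone. Moreover $S=O(1)$, and the first and second derivatives of $S$ in $(t,x)$ are $O(\sqrt{L/t}+1/L)=O(1/L)$. Since $J_0(\sqrt S)$ is entire in $S$, at these points both $E_j$ equal $(4\pi t)^{-1}J_0(|x_h|\sqrt{2L/t})+O(1/(Lt))$, and their first and second derivatives are $O(1/(Lt))$. This proves (2).
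\end{proof}

\section{Nonlinear estimates}\label{S4}
Let $w(\tau,\xi)=\sum_\La(|\tau-\La(\xi)|+1/T)^{-1}$. With $I$ ranging over subintervals of $[0,T]$, define
\begin{align*}
\|U\|_Z={}&\|U\|_{L^\infty L^2}+\sup_I\|w^{-1}\widetilde{1_IU}\|_{L^\infty}+\sup_KK^{1/2}\|U\|_{L^2(I_K)L^\infty}\\
&+\sup_{K,Q}K^{1/2}\|\chi_{R_{K,Q}}P_QU\|_{L^\infty(I_K)L^2},\\
\|F\|_Y={}&\sup_{I,\,R\ge0}\big\|\ip{Rr}^{1/2}\big(1_I(1-\chi_R)F\big)^\sim\big\|_{L^\infty}\\
&+\sup_K\sup_{I\subset I_K}K^{1/2}\big(\|\widetilde{1_IF}\|_{L^2_\xi L^\infty_\tau}+\|F\|_{L^2(I)L^2}\big).
\end{align*}
Note that $\|U\|_{L^1L^\infty}\les\|U\|_Z$.

\subsection{The inhomogeneous equation}

\begin{proposition}\label{lin}
Let $U_0\in L^1$ and $F\in L^1_{t,x}$ be $N$-limited. The solution of $(\partial_t+\LL)U=F$, $U(0)=U_0$, satisfies $\|U\|_Z\les\|U_0\|_{L^1}+\|F\|_Y$.
\end{proposition}
\begin{proof}
Normalize the right side to $1$. Since
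\[
\Pi_\La\hat U(t)=e^{-it\La}\Pi_\La\big(\hat U_0+\widetilde{1_{[0,t]}F}(\La,\xi)\big),
\]
we have $|\hat U|\lesssim1$. This bounds $\|U\|_{L^\infty L^2}$ and gives $|\widetilde{1_IU}|\lesssim T$. Integration by parts in time gives $|(\tau-\La)\Pi_\La\widetilde{1_IU}|\lesssim1$. So the second term in $\|U\|_Z$ is bounded too.

For the last two terms fix $K,Q$, put $R=R_{K,Q}$, and estimate $P_QU$ on $I_K$. If $K\le2$ or $R\la<1$, then $\la^2q\les1/K$, and it is enough to use $\|P_QU\|_{L^2}^2+\|P_QU\|_{L^\infty}\lesssim\la^2q$.

Otherwise let $\mathfrak F=\delta_{t=0}U_0+1_{[0,K/2]}F$. Write $P_QU=V_1+V_2+V_3$, corresponding to the sources $\chi_R\mathfrak F$, $(1-\chi_R)\mathfrak F$ and $1_JF$, where $J=[K/2,2K]$. On $I_K$ we have $V_j=e^{-t\LL}f_j$ for $j=1,2$, with $4N$-limited $f_j$.

Since $|\widetilde{\chi_R\mathfrak F}|\lesssim1$, Lemma \ref{out} controls $V_1$ in $|x_h|\le2R$. Also $\|f_1\|_{L^2}\lesssim\la q^{1/2}$. By Proposition \ref{str}, the $L^2L^\infty$ norm of $V_1$ in $|x_h|\ge R$ is $\les(\la q/R)^{1/2}\les K^{-1/2}$.

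By \eqref{L1} and the definition of $Y$, we have $|\hat f_2|\les(R\la)^{-1/2}$. So $\|f_2\|_{L^2}\les K^{-1/2}$, and Proposition \ref{str} gives the required bound for $V_2$.

The definition of $Y$ gives $\|V_3(t)\|_{L^2}\lesssim K^{-1/2}$. For the $L^2L^\infty$ norm, let $h$ be the trapezoidal function supported in $[0,2K+1]$ and equal to $1$ on $[1,2K]$. Then $\|\hat h\|_{L^1}\lesssim\log T$. In Duhamel's formula write $1_{t>s}=h(t-s)+h_0(t-s)$, where $h_0$ is bounded and supported in $[0,1]$. By the inequalities of Bernstein and Young, $h_0$ contributes $\les\|F\|_{L^2(J)L^2}\lesssim K^{-1/2}$. Fourier inversion of $h$ writes the other term as a superposition, of total mass $\lesssim\log T$, of waves $e^{-i\tau t}e^{-t\LL}P_Qf_\tau$ with $\Pi_\La\hat f_\tau=\Pi_\La\widetilde{1_JF}(\La+\tau,\xi)$. As $\|f_\tau\|_{L^2}\lesssim K^{-1/2}$, Proposition \ref{str} concludes the proof.
\end{proof}

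\subsection{Products}
Let $\mathsf h(\tau)=1+(|\tau|+1/T)^{-1}$.

\begin{lemma}\label{res}
Let $\La_1,\La_2$ be branches, $\tau\in\R$ and $\xi\in\R^2$. With $\xi_j=(r_j,z_j)\in\R^2$ and $\xi_2=\xi-\xi_1$,
\[
\int_{|\xi_1|,|\xi_2|\le N}(|r_1|+|r_2|)\,\mathsf h\big(\tau-\La_1(\xi_1)-\La_2(\xi_2)\big)d\xi_1\les\min\{T,|\xi|^{-1}\}.
\]
\end{lemma}
\begin{proof}
The bound by $T$ is trivial, and we may assume $0<|\xi|\le2N$. Let $\Phi=\La_1(\xi_1)+\La_2(\xi_2)$. The regions $\max|r_j|\le1/T$ and $|\Phi-\tau|\ge1$ contribute $\les1$. So it suffices to show, for dyadic $\la\in[1/T,N]$ and $h\in[1/T,1]$, that
\begin{equation}\label{sub}
\la\,\big|\{\la/2<\max|r_j|\le\la,\ |\Phi-\tau|\le h\}\big|\les h/|\xi|.
\end{equation}
Use the variables $\xi_j'=(r_j/\la,z_j)$. By Lemma \ref{sep},
\[
\la^{-2}|\nabla_{\xi_1'}\Phi|\gtrapprox\min\{|\xi_1'-\xi_2'|,|\xi_1'+\xi_2'|\}\gtrapprox|\xi_1'-\xi_2'|\,|\xi|.
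\]
The set $|\xi_1'-\xi_2'|\sim b$ has diameter $\lesssim b$. By Lemma \ref{vdc}, its intersection with $\{|\Phi-\tau|\le h\}$ has area $\les h/(\la^2|\xi|)$ in these variables. There are $\les1$ dyadic values $b\ge1/T$, and the remaining disc has area $\lesssim T^{-2}$. With the Jacobian $\la$, this proves \eqref{sub}.
\end{proof}

Let $\zeta(x_h)=\chi(|x_h|/2)-\chi(|x_h|)$, so that $1-\chi_R=\sum_{j\ge0}\zeta(x_h/(2^jR))$ for $R>0$.

\begin{lemma}\label{conv}
Let $g_1,g_2$ be scalar and $N$-limited, with $|\tilde g_j|\le w\,\varphi_{\la_j}(r)$. Put $\vartheta=(\min\la_j/\max\la_j)^{1/2}$. Let $\zeta_*$ be $\zeta$ or one of its first derivatives. Then for $R>0$,
\[
|\xi|\,|\widetilde{g_1g_2}|\les1,\qquad|\xi|\,\big|\big(\zeta_*(x_h/R)g_1g_2\big)^\sim\big|\les\vartheta(Rr)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Fix $\tau,r,z$. The convolution in $\tau$ of the majorants of $\tilde g_1$ at $(r_1,z_1)$ and of $\tilde g_2$ at $(r_2,z-z_1)$ is at most a constant times
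\[
\mathcal H(r_1,r_2,z_1)=\log T\sum_{\La_1,\La_2}\mathsf h\big(\tau-\La_1(r_1,z_1)-\La_2(r_2,z-z_1)\big).
\]
We restrict $\mathcal H$ to the frequency supports and extend it evenly in $r_1$ and $r_2$. On these supports $|r_1r_2|^{1/2}\lesssim\vartheta(|r_1|+|r_2|)$. So Lemma \ref{res} gives
\[
\mathcal G(r'):=\iint|r_1(r'-r_1)|^{1/2}\mathcal H(r_1,r'-r_1,z_1)\,dr_1dz_1\les\vartheta\min\{T,|(r',z)|^{-1}\}1_{|r'|\le2N}.
\]
If $k\ge0$ satisfies $\int_{-2N}^{2N}k\les1$, and $k(r')\lesssim1/r$ for $|r'|\le r/2$, then
\begin{equation}\label{avg}
\int k\,\mathcal G\,dr'\les\vartheta/|\xi|.
\end{equation}
Indeed, if $|z|\ge r$ or $|r'|\ge r/2$, then $|(r',z)|\gtrsim|\xi|$. Elsewhere $k\lesssim1/|\xi|$, and $\int\mathcal G\les\vartheta$.

For the second assertion, expand $\tilde g_1$, $\tilde g_2$ and $\zeta_*$ in angular modes. The integral in $x_h$ produces $\les1$ kernels
\[
\mathcal K=\int\zeta_0(s/R)J_n(sr)J_{n_1}(sr_1)J_{n_2}(sr_2)\,sds,\qquad\zeta_0\in C_c^\infty(0,\infty),
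\]
and each contributes $\lesssim\int|\mathcal K|\,\mathcal H\,r_1r_2\,dr_1dr_2dz_1$. By \eqref{bes} and two integrations by parts,
\[
|\mathcal K|\les(Rr)^{-1/2}(r_1r_2)^{-1/2}\sum_{\pm,\pm}R\ip{R(r\pm r_1\pm r_2)}^{-2}.
\]
Now apply \eqref{avg} with $k(r')=R\ip{R(r-r')}^{-2}$.

For the first assertion we drop the factors $\varphi_{\la_j}$ and take $\vartheta=1$. Suppose $r\ge1/T$. In the horizontal convolution use the coordinates $r_1=|\eta_h|$, $r_2=|\xi_h-\eta_h|$. Let $X_+=(r_1+r_2)^2-r^2$ and $X_-=r^2-(r_1-r_2)^2$, so that $X_++X_-=4r_1r_2$. By Heron's formula the area element has density
\[
4r_1r_2(X_+X_-)^{-1/2}\le2(r_1r_2)^{1/2}\big(X_+^{-1/2}+X_-^{-1/2}\big).
\]
So \eqref{avg} applies with $k(r')=|r'^2-r^2|^{-1/2}$. If $r<1/T$, increase $r$ to $1/T$ and $N$ to $2N$ in the majorant. Since $|\nabla\La|\le1$, this costs only a constant factor, and the previous case applies.
\end{proof}

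\begin{proposition}\label{prod}
Let $g_1,g_2,g_3$ be scalar and $N$-limited. Then
\[
\|\nabla(g_1g_2)\|_Y\les\|g_1\|_Z\|g_2\|_Z.
\]
If $g_1g_2g_3h$ is $N$-limited, then $\|\nabla(g_1g_2g_3h)\|_Y\les\|h\|_{L^\infty_{t,x}}\prod_j\|g_j\|_Z$.
\end{proposition}
\begin{proof}
Normalize all norms on the right to $1$. For the first estimate, it suffices to treat $H=1_I\,P_{Q_1}g_1\,P_{Q_2}g_2$, where $Q_j=(\la_j,q_j)$ and $\la_1q_1\ge\la_2q_2$.

Lemma \ref{conv} gives $|\widetilde{\nabla H}|\les1$. Multiplication by $\chi_R$ preserves this bound, which handles the first term of the $Y$ norm when $Rr\le1$. When $Rr>1$, write
\[
\zeta(x_h/R')\nabla H=\nabla\big(\zeta(x_h/R')H\big)-R'^{-1}(\nabla\zeta)(x_h/R')H,\qquad R'=2^jR.
\]
Use $1/R'\le|\xi|$ and Lemma \ref{conv}, and sum over $j\ge0$.

Now let $I\subset I_K$. The inequalities of H\"older and Bernstein give $\|\nabla H\|_{L^2L^2}\les K^{-1/2}$. With $R=R_{K,Q_1}$ we have
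\[
\|\widetilde{\chi_RH}\|_{L^2_\xi L^\infty_\tau}\lesssim\|\chi_RP_{Q_1}g_1\|_{L^\infty(I)L^2}\|P_{Q_2}g_2\|_{L^1(I)L^\infty}\lesssim K^{-1/2}.
\]
By Lemma \ref{conv}, $|\xi||((1-\chi_R)H)^\sim|\les\vartheta(Rr)^{-1/2}$. We need these bounds only on the support of $\tilde H$, where $r\le4\max\la_j$ and $|z|\le4\max q_j$. On this set $|\xi|\les1$, and
\[
\int\vartheta^2(Rr)^{-1}d\xi\lesssim R^{-1}\min\la_j\max q_j\le R^{-1}\la_1q_1\les K^{-1}.
\]
This proves the first estimate.

For $H=g_1g_2g_3h$ and $I\subset I_K$, H\"older's inequality gives $\|H\|_{L^1_{t,x}}\les1$, $\|H\|_{L^1(I)L^2}\le K^{-1}$ and $\|H\|_{L^2(I)L^2}\les K^{-1/2}$. By Bernstein's inequality, $\nabla H$ obeys these bounds up to a factor $CN$. Together with \eqref{L1}, they control $\|\nabla H\|_Y$.
\end{proof}

\section{Long time existence -- the lower bound in Theorem \ref{T1}}\label{S5}
For an integer $s\ge3$ put $\|W\|_{s,T}=\|W\|_{L^\infty([0,T])H^s}+\|W\|_{L^1([0,T])W^{s-2,\infty}}$.

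\begin{theorem}\label{long}
For each integer $s\ge3$ there is $C_s$ with the following property. Let $N,T\ge C_s$ and $A=(N\log T)^{C_s}$. Let $W^\flat$ be real and $N$-limited, and assume
\[
\|W^\flat\|_{L^1}\le\delta\le A^{-1},\qquad\|W_0-W^\flat\|_{H^s}\le T^{-2}.
\]
Then $T_*(W_0)>T$, and
\[
\|W\|_{s,T}\le A\delta+C_s/T,\qquad\|W-e^{-t\LL}W_0\|_{s,T}\le A\delta^2+C_s/T.
\]
\end{theorem}
\begin{proof}
Constants may now depend on $s$. Rounding $T$ up affects only constants, so let $T=2^{k_0}$. The conservative unknown $U=(U^0,U')=(n-1,nu)$ is an analytic function $\Psi(W)=W+O(|W|^2)$ near $0$. It solves
\[
(\partial_t+\LL)U=\mathcal N(U):=-\Big(0,\ \dv\frac{U'\otimes U'}{1+U^0}+\nabla\big(p(1+U^0)-p(1)-U^0\big)\Big).
\]
The part of $\mathcal N$ of homogeneity $j\ge2$ consists of $O(1)$ first derivatives of monomials, with coefficients bounded uniformly in $j$.

For $1\le k\le k_0$ define $U_k$ recursively. Its initial value is the coefficient of $\varsigma^k$ in $\Psi(\varsigma W^\flat)$, and $(\partial_t+\LL)U_k$ is the coefficient of $\varsigma^k$ in $\mathcal N(\sum_{l<k}\varsigma^lU_l)$. In particular $U_1=e^{-t\LL}W^\flat$. A derivative raises the degree by at most $1$, and the propagator by at most $2$. By induction, $U_k$ is $(k(N+5)-3)$-limited.

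We may thus apply Propositions \ref{lin} and \ref{prod} with a fixed parameter $N'\sim Nk_0$ in place of $N$. Extra factors are bounded in $L^\infty$ by Bernstein's inequality. For $b_k=\|U_k\|_Z$ and some $1\le B\les1$ we obtain
\[
b_k\le(B\delta)^k+\sum_{j\ge2}\ \sum_{k_1+\dots+k_j=k}\ \prod_{i=1}^jBb_{k_i}.
\]
The sums $S_l=\sum_{k\le l}(16B^3\delta)^{-k}b_k$ satisfy $S_l\le(8B^2)^{-1}+\sum_{j\ge2}(BS_{l-1})^j$. So $S_l\le(4B^2)^{-1}$ by induction. Consequently, in the Banach algebra $\mathcal X=L^\infty H^{s+3}\cap L^1W^{s+1,\infty}$,
\[
\|U_k\|_{\mathcal X}\le(B_1\delta)^k,\qquad B_1\les1.
\]

If $C_s$ is large, $U^{[\varsigma]}=\sum_{k\le k_0}\varsigma^kU_k$ is small in $\mathcal X$ for all complex $|\varsigma|\le8$. On this disc $\mathcal N(U^{[\varsigma]})$ and $\Psi(\varsigma W^\flat)$ are holomorphic and bounded, with values in $L^\infty H^s$ and $H^s$. Their Taylor polynomials of degree $k_0$ are $(\partial_t+\LL)U^{[\varsigma]}$ and $U^{[\varsigma]}(0)$. By Cauchy's estimates, the remainders at $\varsigma=1$ are $O(8^{-k_0})=O(T^{-3})$.

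Hence $W^a=\Psi^{-1}(U^{[1]})$ solves \eqref{E2} with an error $O(T^{-2})$ in $L^1H^s$. Moreover $\|W^a(0)-W_0\|_{H^s}\lesssim T^{-2}$ and $\|W^a-U_1\|_{\mathcal X}\lesssim(B_1\delta)^2$. Lemma \ref{stab} gives existence on $[0,T]$ and $\|W-W^a\|_{L^\infty H^s}\lesssim T^{-2}$. Since also $\|e^{-t\LL}W_0-U_1\|_{H^s}\le T^{-2}$, the estimates follow by Sobolev embedding.
\end{proof}

To apply this, let $\Theta=x_1\partial_2-x_2\partial_1$ act componentwise. It is skew-adjoint on $H^s$ and commutes with $|\nabla|$. The function $W^\flat=\chi(2|\nabla|/N)\chi(2i\Theta/N)W_0$ is real and $N$-limited. The two cutoffs are convolutions, on $\R^3$ and on the circle, with kernels bounded in $L^1$. Thus for every $j\ge0$,
\begin{equation}\label{trunc}
\|W^\flat\|_{L^1}\lesssim\|W_0\|_{L^1},\qquad\|W_0-W^\flat\|_{H^s}\le(2/N)^j\big(\||\nabla|^jW_0\|_{H^s}+\|\Theta^jW_0\|_{H^s}\big).
\end{equation}

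\begin{proof}[Proof of the lower bound in Theorem \ref{T1}]
Take $s=3$, $N=\delta^{-1/(2C_3)}$, $T=N^{m/8}$ and $j=m-3\ge m/4$. For small $\delta$, \eqref{trunc} gives $\|W^\flat\|_{L^1}\le C\delta\le A^{-1}$ and $\|W_0-W^\flat\|_{H^3}\le T^{-2}$. Theorem \ref{long} yields the claim with $c_\gamma=1/(16C_3)$.
\end{proof}

Taking instead $N=\delta^{-1/(4C_s)}$ and $j$ large, we obtain the flow that will carry the wake.

\begin{corollary}\label{back}
Let $G\in\mathcal S$, $s\ge3$, $M\ge2$ and $T=\delta^{-M}$. For small $\delta$, the solution $W^b$ with data $\delta G$ exists on $[0,T]$, and
\[
\|W^b\|_{s,T}\le\delta^{1/2},\qquad\|W^b-\delta e^{-t\LL}G\|_{s,T}\le\delta^{3/2}.
\]
\end{corollary}

\begin{remark}\label{Gev}
Suppose that $G\in L^1$ and $\||\nabla|^jG\|_{H^3}+\|\Theta^jG\|_{H^3}\le C^{j+1}(j!)^\sigma$ for all $j$, where $\sigma\ge1$. Choose $N=\delta^{-1/(4C_3)}$, and let $j$ be a small multiple of $N^{1/\sigma}$. The error in \eqref{trunc} is then at most $\exp(-cN^{1/\sigma})$. So $T_*(\delta G)\ge\exp(\delta^{-c_\gamma/\sigma})$ for small $\delta$.
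\end{remark}

\section{Trapped sound -- proof of Theorems \ref{T1} and \ref{T2}}\label{S6}
Fix $G,m,k$ as in Theorem \ref{T2}. Constants may depend on them, and $o(1)$ refers to $\delta\to0$, uniformly in time. The strength of the wake, the depth of the pulse and its phase are
\[
\beta=\frac{(1+\alpha)|\mathfrak m(G)|}{4\pi}\,\delta,\qquad L=\frac1{4\beta},\qquad\psi=x_3-t+L+\beta\log t+\frac{|x_h|^2}{4t}.
\]
The pulse will have frequency $\omega$, width $\ell\sqrt t$ and $L^2$ size $\kappa$, for $t_0\le t\le T$. With $\nu=1/(3m)$, we choose
\[
\omega=\delta^{-1-3\nu},\qquad\ell^2=\delta^{1+2\nu},\qquad\kappa=\delta^{m+6k+4},\qquad t_0=\delta^{-6},\qquad T=\kappa^{-2}.
\]
Put $\mu=\ell\omega^{-1/2}$. Then $\ell^{-1}\le\omega\le\delta^{-4/3}$, $\kappa=o(\mu)$ and $\beta\log T=o(1)$.

\subsection{The initial data}
Let $W^b$ be given on $[0,T]$ by Corollary \ref{back}, with $s=m+3$. We add to it, at time $t_0$, the pulse
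\[
V_*=\kappa\mu^{-1}t_0^{-1/2}\,\chi\Big(\frac{|x_h|}{\ell\sqrt{t_0}}\Big)\,\chi\big(\omega\psi(t_0,x)+2\big)\,(1,e_3).
\]
It is supported in $\{\psi\le0,\ |x|\le2t_0\}$, and $\|V_*\|_{L^2}\sim\kappa$, $\|V_*\|_{H^m}\lesssim\kappa\omega^m=\delta^{6k+3}$.

By Lemma \ref{stab}, the solution $W^*$ with $W^*(t_0)=W^b(t_0)+V_*$ exists on $[0,t_0]$. Its initial value $W_0^*$ is smooth, and $\|W_0^*-\delta G\|_{H^m}\lesssim\delta^{6k+3}$. By finite speed of propagation, $W_0^*-\delta G$ is supported in $|x|\le4t_0$. Hence $\|\ip{x}^k(W_0^*-\delta G)\|_{H^m}\lesssim\delta^3$, as required.

Let $W_0$ be so close to $W_0^*$ in $H^3$ that its solution $W$ exists on $[0,t_0]$ and $\|W(t_0)-W^*(t_0)\|_{H^3}\le T^{-2}$. \emph{Suppose, for a contradiction, that $T_*(W_0)>T$.}

We compare $W$ with the solution $\bar W$ defined by $\bar W(t_0)=W(t_0)-V_*$. By Lemma \ref{stab}, $\bar W$ exists on $[t_0,T]$ and stays within $O(T^{-2})$ of $W^b$ in $H^3$. Put
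\[
\mathsf e(t)=\|\bar W(t)-\delta e^{-t\LL}G\|_{L^\infty}+\delta^2/t.
\]
On $[t_0,T]$, Corollary \ref{back} and Lemma \ref{rel}(1) give
\begin{equation}\label{bd}
\|\bar W\|_{L^\infty_{t,x}}+\|\bar W\|_{L^1W^{1,\infty}}\lesssim\delta^{1/2},\qquad\|\mathsf e\|_{L^1\cap L^\infty}\lesssim\delta^{3/2},\qquad\int\eta(t)\,dx\lesssim\kappa^2.
\end{equation}
In the layer $|\psi|\le1$ we have $|x|\ge t/2$. There, for any fixed $B$, Lemma \ref{wake} gives
\begin{align}
|\bar W|&\lesssim\delta/t+\mathsf e,\qquad|\bar W|^2\lesssim\mathsf e,\label{far}\\
\bar W&=-\frac\beta{(1+\alpha)t}J_0\Big(|x_h|\sqrt{2L/t}\Big)(1,e_3)+O_B(\mathsf e)\qquad\text{if }|x_h|^2\le B\delta t.\label{near}
\end{align}

\subsection{The front of the pulse}

\begin{lemma}\label{front}
For $t_0\le t\le T$, we have $W=\bar W$ wherever $\omega\psi>1$.
\end{lemma}
\begin{proof}
Let $y=|x_h|/t$. Then $|\nabla_h\psi|=y/2$ and $|\nabla\psi|\le1+y^2/8$, so
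\[
\mathcal E:=\partial_t\psi+\bar u\cdot\nabla\psi+(1+\alpha\bar\rho)|\nabla\psi|\le\frac\beta t-\frac{y^2}8+\alpha\bar\rho+\bar u_3+Cy|\bar W|.
\]
We claim that $\mathcal E\le C_1\mathsf e$ in $|\psi|\le1$. By \eqref{far}, $\mathcal E\le-y^2/16+C(\delta/t+\mathsf e)$. This proves the claim for $|x_h|^2\ge B\delta t$, with $B$ a large constant. For $|x_h|^2\le B\delta t$ we have $y\le\delta$, hence $y|\bar W|\lesssim\mathsf e$. Since $J_0(s)\ge1-s^2/4$ for all real $s$, and $\beta L=1/4$, \eqref{near} gives
\[
\alpha\bar\rho+\bar u_3\le-\frac\beta t+\frac{y^2}8+C\mathsf e.
\]
This proves the claim. Now apply Lemma \ref{rel}(2) to $\psi-C_1\int_{t_0}^t\mathsf e$, noting that $C_1\int\mathsf e\le1/\omega$ by \eqref{bd}.
\end{proof}

\subsection{The test function}
Let $\mathsf D=\partial_t+\partial_3$, and define
\[
\varpi=\frac1{1+\alpha}\Big(\frac{|x_h|^2}{8t^2}-\frac\beta t\Big),\qquad a=t^{-1/2}\chi\Big(\frac{|x_h|}{\ell\sqrt t}\Big)^2,\qquad\phi=ae^{\omega\psi}.
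\]
The eikonal and transport equations
\[
\mathsf D\psi+\tfrac12|\nabla_h\psi|^2+(1+\alpha)\varpi=0,\qquad\partial_ta+\nabla_h\psi\cdot\nabla_ha+\tfrac12a\Delta_h\psi=0
\]
hold exactly. Therefore
\begin{equation}\label{par}
2\mathsf D\phi+\omega^{-1}\Delta_h\phi+2(1+\alpha)\omega\varpi\phi=\omega^{-1}e^{\omega\psi}\Delta_ha.
\end{equation}
We test \eqref{diff} against the pair $(\phi^0,\Phi)$ given by
\[
\phi^0=\phi-\omega^{-1}\mathsf D\phi-2\varpi\phi,\qquad\Phi=\phi e_3+\Phi_h,\qquad\Phi_h=\frac{\omega\nabla_h\phi+e_3\times\nabla_h\phi}{\omega^2+1}.
\]
On all these functions $\partial_3$ acts as multiplication by $\omega$. For $I(t)=\int(\phi^0V^0+\Phi\cdot V')dx$ we find
\begin{equation}\label{dI}
I'(t)=\int\big(R^0V^0+R'\cdot V'+\mathcal Q:\nabla\Phi\big)dx,
\end{equation}
where
\begin{align*}
R^0&=\partial_t\phi^0+(1+\alpha\bar\rho)^2\dv\Phi-\bar u\otimes\bar u:\nabla\Phi,\\
R'&=\partial_t\Phi+\nabla\phi^0+e_3\times\Phi+(\nabla\Phi+\nabla\Phi^\top)\bar u.
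\end{align*}
By Lemma \ref{front} only the region $\omega\psi\le1$ matters, and all pointwise bounds below refer to it. Let
\[
\mathsf w=t^{-1/2}e^{\omega\psi/2}\,1_{\{|x_h|\le2\ell\sqrt t,\ \omega\psi\le1\}}.
\]
Direct computation gives
\begin{equation}\label{wn}
\|\mathsf w\|_{L^1}\sim\mu^2t^{1/2},\qquad\|\mathsf w\|_{L^2}\sim\mu,\qquad\|\mathsf w\|_{L^\infty}\sim t^{-1/2},
\end{equation}
and $|(t\mathsf D)^i(\sqrt t\nabla_h)^j\phi|\lesssim\omega^{i+j}e^{\omega\psi/2}\mathsf w$ for $i+j\le2$. In particular,
\begin{equation}\label{sz}
\begin{gathered}
|\phi^0-\phi|+|\Phi_h|\lesssim t^{-1/2}\mathsf w,\qquad|\nabla\Phi|\lesssim\omega e^{\omega\psi/2}\mathsf w,\\
\nabla\Phi=\omega\phi\,e_3\otimes e_3+O(\omega t^{-1/2}\mathsf w),\qquad|\nabla_h\Phi_h|\lesssim\omega t^{-1}\mathsf w.
\end{gathered}
\end{equation}

\begin{lemma}\label{adj}
We have $|R^0|+|R'|\le f(t)\mathsf w$, where $\int_{t_0}^Tf=o(1)$.
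\end{lemma}
\begin{proof}
Take $f=C(\omega\mathsf e+\delta^\nu/t+\delta\|\bar W\|_{L^\infty})$. Its integral is $o(1)$ by \eqref{bd}. Write $\equiv$ for equality up to $O(f\mathsf w)$. Terms of size $\omega t^{-3/2}\mathsf w$ are negligible, since $\omega t_0^{-1/2}\le\delta$.

We first replace $\bar W$ by $\varpi(1,e_3)$ and discard the terms quadratic in $\bar W$. In $\psi\ge-1$ we use \eqref{far}, \eqref{near} and $J_0(s)=1-s^2/4+O(s^4)$. The error is
\[
\lesssim\omega\big(\mathsf e+\delta(L\ell^2)^2/t\big)\mathsf w\lesssim(\omega\mathsf e+\delta^\nu/t)\mathsf w.
\]
In $\psi<-1$ it is $\lesssim\omega e^{-\omega/2}(\|\bar W\|_{L^\infty}+1/t)\mathsf w$, which is also negligible. Now \eqref{sz} and $\partial_t=\mathsf D-\omega$ give
\begin{align*}
R'_3&\equiv\mathsf D\phi-\omega\phi+\omega\phi^0+2\omega\varpi\phi=0,\\
R'_h&\equiv(\nabla_h\phi-\omega\Phi_h+e_3\times\Phi_h)+\mathsf D\Phi_h+\nabla_h(\phi^0-\phi),\\
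R^0&\equiv2\mathsf D\phi+\frac\omega{\omega^2+1}\Delta_h\phi+2(1+\alpha)\omega\varpi\phi+\mathsf D(\phi^0-\phi).
\end{align*}
The first bracket in $R_h'$ vanishes by the choice of $\Phi_h$. The terms $\mathsf D\Phi_h$, $\nabla_h(\phi^0-\phi)$ and $\mathsf D(\phi^0-\phi)$ are $O(\omega t^{-3/2}\mathsf w)$. Replacing $\omega/(\omega^2+1)$ by $1/\omega$ costs $O(\mathsf w/(\omega t))$. By \eqref{par}, what remains is
\[
\omega^{-1}e^{\omega\psi}\Delta_ha=O\big(\mathsf w/(\omega\ell^2t)\big)=O(\delta^\nu\mathsf w/t).\qedhere
\]
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{T2}]
Let $\eta_i=nv_i^2+\mathfrak p\lesssim\eta$. As $\bar n$ is close to $1$, we have $\mathfrak p\gtrsim(V^0)^2$ for $n\le2$ and $\mathfrak p\gtrsim n$ for $n\ge2$. Hence
\begin{equation}\label{coer}
|V^0|+n|v_i|\lesssim\eta_i^{1/2}+\eta_i,\qquad i=1,2,3.
\end{equation}
With \eqref{bd} and \eqref{wn}, this gives $\int\mathsf w(|V^0|+|V'|)\lesssim\mu\kappa$. By \eqref{sz} and $V'=nv+V^0\bar u$, it follows that
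\begin{equation}\label{I}
|I(t)|\lesssim\mu\kappa,\qquad I(t)=\int\phi(V^0+nv_3)\,dx+o(\mu\kappa).
\end{equation}
At time $t_0$, both $V^0$ and $nv_3$ are comparable to the nonnegative first component of $V_*$. Therefore $I(t_0)\gtrsim\mu\kappa$.

The quadratic term in \eqref{dI} is
\[
\mathcal Q:\nabla\Phi=\omega\phi\,\eta_3+nv_3v_h\cdot(\nabla_h\phi+\omega\Phi_h)+O(|\nabla_h\Phi_h|\eta).
\]
We have $\omega|\Phi_h|\le|\nabla_h\phi|$. Because the cutoff in $a$ is a square, we also have $|\nabla_h\phi|^2\lesssim\omega^2t^{-1}\phi\,\mathsf w$. So Young's inequality and \eqref{sz} give
\[
\mathcal Q:\nabla\Phi\ge\tfrac12\omega\phi\,\eta_3-C\omega t^{-3/2}\eta.
\]
The space-time integral of the last term is $O(\kappa^2)=o(\mu\kappa)$. Integrating \eqref{dI} and using Lemma \ref{adj}, we obtain a constant $c>0$ such that
\begin{equation}\label{mono}
I(t)\ge c\mu\kappa+\frac\omega2\int_{t_0}^t\!\int\phi\,\eta_3\,dx\,dt',\qquad t_0\le t\le T.
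\end{equation}
In particular $I(t)\ge c\mu\kappa$ throughout. Then \eqref{I}, \eqref{coer}, \eqref{wn} and the Cauchy--Schwarz inequality yield
\[
\mu\kappa\lesssim\mu t^{1/4}\Big(\int\phi\,\eta_3\,dx\Big)^{1/2}+\kappa^2,\qquad\text{so}\qquad\int\phi\,\eta_3\,dx\gtrsim\kappa^2t^{-1/2}.
\]
Thus a fixed fraction of the energy of the pulse stays in the beam. Inserting this in \eqref{mono} and using \eqref{I}, we get
\[
\mu\kappa\gtrsim I(T)\gtrsim\omega\kappa^2\sqrt T=\omega\kappa.
\]
This is false for small $\delta$, since $\mu\le1$ and $\omega\to\infty$. Hence $T_*(W_0)\le T=\delta^{-2m-12k-8}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T1}]
Choose $G\in C_c^\infty$ with $\mathfrak m(G)<0$ and $\|\ip{x}^mG\|_{H^m}\le1/2$. Apply Theorem \ref{T2} with $k=m$, and note that $14m+8\le16m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Let $\mathcal O_j$ be the interior in $\mathcal S$ of the set of $G$ such that $T_*(\delta G)\le\mathcal T(|\delta|)$ for some $0<|\delta|<1/j$. Let $G\in C_c^\infty$ have $\mathfrak m(G)\ne0$, and let $m\ge3$. Apply Theorem \ref{T2} to $G$ or $-G$, with $k=m$ and $\delta$ small. Then $\pm W_0^*/\delta$ lies in $\mathcal O_j$, at distance at most $\delta$ from $G$ in the norm $\|\ip{x}^m\cdot\|_{H^m}$. These norms define the topology of $\mathcal S$, and such $G$ are dense. So each $\mathcal O_j$ is open and dense, and $\bigcap_j\mathcal O_j$ is the required set.
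\end{proof}

\end{document}
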